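\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{condition}{Condition}
\newtheorem{Def}[condition]{Definition}
\newtheorem{lemma}[condition]{Lemma}
\newtheorem{prop}[condition]{Proposition}
\newtheorem{theorem}[condition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[condition]{Remark}
\numberwithin{equation}{section}
\numberwithin{condition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Step}[1]{\par\medskip\noindent\underline{\textit{Step #1.}}\ }
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ran}{ran}

\title[Failure of asymptotic completeness]{Failure of asymptotic completeness for time-periodic $N$-body systems}
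\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that asymptotic completeness can fail for $N$-body Schr\"odinger operators with time-periodic short-range pair potentials. The counterexample consists of $N\geq4$ identical particles on the line, which may be bosons or fermions. The pair potential is smooth, arbitrarily weak and of order $|y|^{-\mu}$, for any given $\mu<2$. Any prescribed finite number of its derivatives obey the usual symbol bounds, provided $N$ is large enough. The system has an infinite dimensional space of states whose kinetic energy tends to infinity. These states are orthogonal to all bound states and to all scattering channels. The acceleration is produced by an infinite sequence of resonant two-body collisions, which follows a time-reversed inelastic collapse.
\end{abstract}
\maketitle

\section{Introduction and main results}

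This paper concerns the long time behaviour of $N$ quantum particles whose pair potentials are of short range and periodic in time. Asymptotic completeness is the assertion that every state of such a system eventually separates into bound clusters which move freely. We show that this assertion is false in general. We construct systems on the line in which the particles never stop colliding and the kinetic energy tends to infinity.

For time-independent short-range potentials, completeness is a theorem of Sigal and Soffer \cite{SS}, with later proofs by Graf \cite{Gr} and Yafaev \cite{Yaf1}. Derezi\'nski \cite{De} extended it to a class of long-range potentials, and Yafaev \cite{Yaf2} found additional scattering channels for potentials of very slow decay. For time-periodic short-range potentials, completeness for two particles goes back to Yajima \cite{Yaj} and Howland \cite{Ho}. Korotyaev \cite{Ko} and Nakamura \cite{Na} treated three particles under additional assumptions.

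The spectral part of the general time-periodic problem is accessible to Mourre theory. M\o ller and Skibsted \cite{MS} proved a Mourre estimate and a limiting absorption principle for the $N$-body Floquet Hamiltonian. This operator is one of the main examples behind the regularity theory of embedded eigenstates in \cite{FMS}, whose counterpart in regular Mourre theory is \cite{MW}. The scattering part has been harder, since the energy is not conserved. The closest earlier work is that of Skibsted \cite{Sk}. He proves that all channel wave operators exist and identifies the sum of their ranges with a finite energy subspace. He records completeness for $N\geq3$ as an open problem and allows for either answer. Our theorem shows that the escape of the energy to infinity really occurs.

The mechanism rests on the Fermi Golden Rule. A static potential of order $|y|^{-\mu}$, $\mu<2$, may have infinitely many eigenvalues $E_n\uparrow0$. They are embedded in the continuous spectrum of the two-body Floquet Hamiltonian. A periodic perturbation turns the $n$-th eigenvalue into a resonance of width of order $\Gamma_n$. We give this resonance two decay channels of equal strength, with relative momenta close to $1$ and to a large number $w_n$. As in the formula of Breit and Wigner \cite{BW}, a pair which enters through the first channel then leaves through the second with probability close to one. The collision sends one of the two particles after a third, which it approaches with relative momentum close to $1$ and at the energy of the next resonance.

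Two requirements compete in this picture. Regularity of the potential forces $\Gamma_n$ to be smaller than a high power of $1/w_n$. On the other hand, the energy of the colliding pair must be sharp on the scale $\Gamma_n$, although the quasi-energy of the whole system has a fixed spread. We reconcile them through the order of the collisions. Each large transfer of momentum takes place inside a nested family of subsystems, each of which started almost at rest in its own centre of mass frame. Every level of nesting gains one power of $1/w_n$.

Read backwards in time, the classical motion is an inelastic collapse in the sense of \cite{BM,MY}. Growth of Sobolev norms caused by resonant time-dependent potentials is known on the circle, see \cite{Bo}. We use no result from these papers. The proofs rely only on standard tools, such as the Feshbach reduction and the IMS localisation formula \cite{CFKS}.

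\subsection{Time-periodic $N$-body systems}

Let $X:=\{x\in\R^N\,|\,x_1+\dots+x_N=0\}$, $\cH:=L^2(X)$ and $p:=-\ii\nabla$. We consider
\begin{equation}
H(t):=p^2+\sum_{i<j}V\Big(t,\frac{x_j-x_i}{\sqrt2}\Big).
\end{equation}
The following condition depends on $\mu>1$, $g>0$ and an integer $\ell\geq0$.

\begin{condition}\label{cond}
The function $V\in C^\infty(\R^2,\R)$ is $2\pi$-periodic in $t$ and even in $y$, and
\begin{equation}\label{eq:symbol}
|\partial_t^\alpha\partial_y^\beta V(t,y)|\leq g\langle y\rangle^{-\mu-\beta}\quad\text{for }2\alpha+\beta\leq\ell.
\end{equation}
\end{condition}

The Dyson series defines the unitary propagator $U(t,s)$ of $H(t)$. We set $U_0(t):=e^{-\ii tp^2}$. A partition $a$ of the particles into clusters gives a splitting $X=X^a\oplus X_a$ into internal and external coordinates. Keeping only the interactions inside the clusters gives a propagator $U^a(t,s)$ on $L^2(X^a)$.

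\begin{Def}
A vector $\psi\in\cH$ is a \emph{channel state} if there are a partition $a$, an eigenvector $\varphi$ of $U^a(2\pi,0)$ and $f\in L^2(X_a)$ such that
\begin{equation}\label{eq:channel}
\lim_{t\to\infty}\big\|U(t,0)\psi-U^a(t,0)\varphi\otimes e^{-\ii tp_a^2}f\big\|=0.
\end{equation}
We denote by $\cH^+$ the closed span of the channel states. The system is \emph{asymptotically complete} if $\cH^+=\cH$.
\end{Def}

Here $L^2(\{0\})=\mathbb{C}$, and the partition with a single cluster is allowed. Thus $\cH^+$ is spanned by the bound states and the ranges of all channel wave operators.

\begin{theorem}[Unbounded acceleration]\label{accel}
Let $1<\mu<2$, $g>0$, $\ell\geq0$ and $N\geq2\ell+4$. There are a potential $V$ satisfying Condition \ref{cond} and a vector $0\neq\psi\in\cH$ such that
\begin{equation}\label{eq:accel}
\lim_{t\to\infty}\big\|\one_{|p|\leq\Lambda(t)}U(t,0)\psi\big\|=0,\qquad\Lambda(t):=\exp\big((\log t)^{1/(2N)}\big).
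\end{equation}
Along a sequence of times tending to infinity, the norm of $U(t,0)\psi$ outside the chamber $\{x_1<\dots<x_N\}$ tends to zero. Moreover $V=V_0(y)+W(t,y)$, where $\partial_t^\alpha\partial_y^\beta W=O(e^{-|y|^\gamma})$ for some $\gamma>0$ and all $2\alpha+\beta\leq\ell$.
\end{theorem}

\begin{theorem}[Incompleteness]\label{incomplete}
The system of Theorem \ref{accel} is not asymptotically complete. The space $\cH\ominus\cH^+$ contains infinite dimensional spaces of totally symmetric and of totally antisymmetric functions.
\end{theorem}

\begin{remark}
The example is one dimensional, and for fixed $N$ only finitely many derivatives obey \eqref{eq:symbol}. We make no claim about three particles, higher dimensions, $\mu\geq2$, or bounds on all derivatives at once. Nor is $V$ of the special form $v(y+c(t))$ which arises in the AC-Stark model.
\end{remark}

\section{Applications}

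We first deduce incompleteness from Theorem \ref{accel} and then spell out two further consequences.

\begin{proof}[Proof of Theorem \ref{incomplete}]
Let $\cH_\infty$ be the set of $\phi\in\cH$ such that $\one_{|p|\leq\Lambda}U(t,0)\phi\to0$ as $t\to\infty$, for every $\Lambda<\infty$. It is a closed subspace, invariant under $U(2\pi,0)$ and under permutations of the particles.

In \eqref{eq:channel} the orbit $\{U^a(t,0)\varphi\}$ is precompact, and the free evolution preserves the momentum distribution of $f$. Hence every channel state $\phi'$ satisfies
\[
\lim_{\Lambda\to\infty}\limsup_{t\to\infty}\|\one_{|p|>\Lambda}U(t,0)\phi'\|=0.
\]
By unitarity, $\cH_\infty\perp\cH^+$.

The vector $\psi$ of Theorem \ref{accel} lies in $\cH_\infty$. Its $N!$ permuted copies concentrate in disjoint chambers along a sequence of times, so they are orthogonal. The symmetric and the antisymmetric parts of $\cH_\infty$ are therefore nonzero. If one of them had finite dimension, it would contain an eigenvector of $U(2\pi,0)$. Such a vector belongs to $\cH^+$, a contradiction.
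\end{proof}

\subsection*{Examples}
\paragraph{\emph{1. Regularity with respect to dilations.}}
Let $A$ be the generator of dilations on $X$. The $k$-fold commutator of a pair potential with $A$ is, up to a phase, $(y\partial_y)^kV$. For $N\geq2k+4$ our potential is thus of class $C^k(A)$, and its first $k$ commutators are short-range pair potentials. For $N\geq4k+4$, the bound \eqref{eq:symbol} covers all derivatives in $(t,y)$ of total order at most $k$. No fixed amount of regularity of this kind implies completeness for all $N$.

\medskip
\paragraph{\emph{2. Growth of the kinetic energy.}}
Let $\phi$ be any Schwartz function which is not orthogonal to $\psi$. By \eqref{eq:accel},
\[
|(\psi,\phi)|\leq\|\psi\|\,\|\one_{|p|>\Lambda(t)}U(t,0)\phi\|+o(1).
\]
Hence $\|pU(t,0)\phi\|\geq c\Lambda(t)$ for large $t$. The kinetic energy grows faster than every power of $\log t$ for an open dense set of Schwartz initial data.

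\section{Preliminaries}

The parameters $N,\ell,\mu$ are fixed from now on. We set $m:=N-1\geq3$ and fix an integer $\sigma$ with
\begin{equation}\label{eq:sigma}
\sigma(2-\mu)>4(2+\ell).
\end{equation}
In particular $\sigma>8$. Positive constants which do not depend on the collision number $n$ are denoted by $c,C$.

Let $e^1,\dots,e^N$ be the standard basis of $\R^N$. The unit vectors $\nu^i:=(e^{i+1}-e^i)/\sqrt2$, $1\leq i\leq m$, form a basis of $X$. We have $\nu^i\cdot\nu^{i+1}=-1/2$, and $\nu^i\cdot\nu^j=0$ for $|i-j|>1$. For $b\in X$ we use the coordinates $b(i):=\nu^i\cdot b$. For a position $x$, the number $x(i)$ is the $i$-th \emph{gap}, and
\begin{equation}\label{eq:gaps}
(x_j-x_i)/\sqrt2=x(i)+\dots+x(j-1).
\end{equation}
We call the indices $1,\dots,m$ \emph{sites}, and write $b\geq0$ if all $b(i)\geq0$. In that case we regard $b$ as a distribution of mass. The mass in an interval $I$ of sites is $|b|_I:=\sum_{i\in I}b(i)$, and $|b|_1$ is the total mass.

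Let $\Pi^ib:=b-b(i)\nu^i$ be the orthogonal projection onto $(\nu^i)^\perp$. It empties the site $i$ and adds $b(i)/2$ to each neighbouring site. We say that $\Pi^i$ \emph{topples} the mass $b(i)$. At an end site half of this mass is lost. A \emph{walk} is a sequence of sites in which consecutive terms are neighbours.

\begin{lemma}\label{pairing}
Let $I$ be an interval of sites, let $\pi_I$ be the orthogonal projection onto the span of $\{\nu^i\}_{i\in I}$, and set $(\xi,b)_I:=\pi_I\xi\cdot\pi_Ib$.
\begin{enumerate}
\item For $i\in I$ we have $(\Pi^i\xi,b)_I=(\xi,\Pi^ib)_I$.
\item For $\xi,b\geq0$ we have $c|\xi|_I|b|_I\leq(\xi,b)_I\leq C|\xi|_I|b|_I$.
\item Toppling along a walk which stays in $I$ and visits all of $I$ multiplies the mass in $I$ by at most $1-2^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $\Pi^i$ and $\pi_I$ commute. Number the sites of $I$ as $1,\dots,r$. Then $(\xi,b)_I=\sum_{i,j\in I}G_{ij}\xi(i)b(j)$, where
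\[
G_{ij}=\frac{2\min(i,j)\,(r+1-\max(i,j))}{r+1}>0
\]
is the inverse Gram matrix. This gives (2).

For (3), note that topplings in $I$ never increase the mass in $I$. By symmetry, suppose that the walk visits $1$ and later $r$. From that visit to $1$ onwards, the first visits to $1,\dots,r$ occur in this order, and each of them passes half of the toppled mass to the right. So at least the fraction $2^{-r}$ of the mass leaves $I$.
\end{proof}

We give $\T:=\R/2\pi\mathbb{Z}$ the normalised measure. The next identity converts stationary estimates into estimates in time.

\begin{lemma}\label{plancherel}
Let $\Delta$ be an interval of length less than $1$, let $\Delta\ni E\mapsto u_E\in L^2(\T\times\R)$ be bounded and measurable, and let $f\in L^2(\Delta;\mathfrak{h})$ for a Hilbert space $\mathfrak{h}$. Then
\[
\frac1{2\pi}\int_\R\Big\|\int_\Delta e^{-\ii Et}u_E(t,\cdot)\otimes f(E)\,dE\Big\|^2dt=\int_\Delta\|u_E\|^2\|f(E)\|^2dE.
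\]
\end{lemma}

\begin{proof}
Expand $u_E$ in a Fourier series in $t$. The intervals $\Delta+j$, $j\in\mathbb{Z}$, are disjoint, so the claim is Plancherel's theorem.
\end{proof}

\section{An accelerating sequence of collisions}

We begin with collisions in which the incoming relative momentum is zero. Given a walk $(i_n)$, we abbreviate $\nu_n:=\nu^{i_n}$ and $\Pi_n:=\Pi^{i_n}$. Let $\epsilon:=1/(4m)$.

\begin{lemma}\label{sticky}
There are a walk $(i_n)_{n\geq1}$ and vectors $b_n\geq0$ with $b_n=\Pi_nb_{n+1}$, such that the following holds with $M_n:=|b_n|_1$.
\begin{enumerate}
\item $M_n\leq M_{n+1}\leq2M_n$ and $M_n\geq\exp(cn^{1/m})$.
\item $b_n(i)\geq cM_n^\epsilon$ for all $i\neq i_n$.
\item If $2\leq l\leq n$ and $i_{l-1}\notin I:=\{i_l,\dots,i_n\}$, then $|b_l|_I\leq CM_l^\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct long finite sequences in reverse order and pass to a limit.

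\Step{1} Fix $M_*\geq2^{m+2}$ with $M_*^{1-\epsilon}\geq m$. Put a large mass $\Lambda$ on every site, and let a walker topple the sites $1,\dots,m$ in this order. The walker then proceeds in rounds.

Let $b$ be the distribution at the start of a round. If $|b|_1<M_*$, we stop. Otherwise set $\theta:=|b|_1^\epsilon$. There are sites with mass at least $\theta$, and the walker's own site, being empty, is not one of them. Among them, take as target the one which was toppled most recently. The walker moves straight towards the target and topples each site it reaches. The round ends as soon as a mass of at least $\theta$ has been toppled. This happens at the target at the latest.

A round has fewer than $m$ steps. The total mass therefore stays above $2^{-m}\theta^{1/\epsilon}$ during the round, and in particular above $4$.

\Step{2} Each toppled mass is at least half of the preceding one. The mass toppled just before a round is at least the threshold $\theta$ of that round, since thresholds do not increase. Hence all masses toppled in the round are at least $2^{-m}\theta$. A site which the walker leaves receives half of the next toppled mass, and keeps it until the walker returns. So at any moment all sites but the walker's carry at least $2^{-m-1}|b|_1^\epsilon$, where $b$ is the current distribution.

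Suppose the total mass is at most $M$. We claim that a block of consecutive topplings which visits at most $r$ sites has length at most $(C\log M)^{r-1}$. This is clear for $r=1$. Let the block lie in an interval $I$ of $r\geq2$ sites. Cut it successively into shortest pieces which visit all of $I$, and a remainder. By induction each piece has length at most $(C\log M)^{r-2}+1$. The mass in $I$ stays between $c$ and $M$, so Lemma \ref{pairing}(3) allows at most $C\log M$ pieces. This proves the claim. In particular the process stops within $(C\log M)^{m-1}$ further steps.

\Step{3} Suppose that a block of consecutive topplings visits exactly the interval $I$, and that the next toppling is at a site outside $I$. Consider the round to which this next toppling belongs, with threshold $\theta$. We show that just before it every site of $I$ carries less than $\theta$.

A site which the walker has occupied in this round, its starting site included, is either empty or carries half of a toppled mass smaller than $\theta$. Any other site of $I$ lies behind the starting site and has not changed during the round. It was toppled in the block. The target lies outside $I$ and was not. By the choice of the target, the site had mass less than $\theta$ when the round began.

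\Step{4} Discard the initial $m$ topplings and list the distributions in reverse order, beginning with the final one. Steps 1--3 show that this finite sequence has the properties (1)--(3), with constants independent of $\Lambda$. It satisfies $M_n\leq2^nM_*$, and its length tends to infinity with $\Lambda$. Along a diagonal subsequence each $i_n$ is eventually constant and each $b_n$ converges. The limit has the required properties.
\end{proof}

Put $s_n:=b_{n+1}(i_n)$. Then
\begin{equation}\label{eq:sn}
cM_n^\epsilon\leq s_n\leq2M_n\leq C2^n,\qquad b_n(i)\geq s_n/2\ \text{ if }|i-i_n|=1.
\end{equation}
Note that every negative power of $M_n$ is $O(n^{-\infty})$.

An uncertainty in the momenta propagates by toppling in the forward direction. Let $\xi_1$ be the vector with all coordinates equal to $1$, and set
\[
\xi_{n+1}:=\Pi_n\xi_n,\qquad\delta_n:=\xi_n(i_n).
\]
As in Step 2 above,
\begin{equation}\label{eq:xilower}
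\delta_{n+1}\geq\delta_n/2,\qquad\xi_n(i)\geq2^{-n}\ \text{ for }i\neq i_{n-1}.
\end{equation}
The second bound in the next lemma is the source of the regularity of $V$.

\begin{lemma}\label{dual}
For $l<n$ we have $\|\Pi_{n-1}\cdots\Pi_l\|\leq CM_l/M_n$. For large $n$,
\begin{equation}\label{eq:cold}
\delta_n\leq CM_n^{-3/4}s_n^{3-N}.
\end{equation}
\end{lemma}

\begin{proof}
We have $(\Pi_{n-1}\cdots\Pi_l\xi)\cdot b_n=\xi\cdot b_l$. Lemma \ref{pairing}(2) gives the first bound on vectors $\xi\geq0$, and hence on all vectors. In particular $\xi_n\to0$, so the walk visits every site.

Let $n$ be so large that all sites occur among $i_1,\dots,i_n$. For $2\leq r\leq m$, let $I_r$ be the interval formed by the $r$ most recently visited sites in this list. Let $l_r$ be the least index such that $i_l\in I_r$ for $l_r\leq l\leq n$. By Lemma \ref{pairing}(1), the number
\[
\mathcal{E}_r:=(\xi_l,b_l)_{I_r}
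\]
is the same for all $l_r\leq l\leq n+1$. In particular $\mathcal{E}_m=\xi_1\cdot b_1$.

Let $r<m$ and $l=l_r$. Lemma \ref{sticky}(3) and Lemma \ref{pairing}(2) give
\[
\mathcal{E}_r\leq CM_n^\epsilon|\xi_l|_{I_{r+1}}\leq CM_n^\epsilon\,\frac{\mathcal{E}_{r+1}}{|b_l|_{I_{r+1}}}.
\]
Let $\xi^*$ be a unit mass at the site in $I_{r+1}\setminus I_r$. It is fixed by all topplings in $I_r$, so $(\xi^*,b_l)_{I_{r+1}}=(\xi^*,b_{n+1})_{I_{r+1}}$. Therefore $|b_l|_{I_{r+1}}\geq c|b_{n+1}|_{I_{r+1}}$. This is at least $cs_n$, and at least $cM_n$ if $r+1=m$. We obtain
\[
\mathcal{E}_2\leq CM_n^{(m-2)\epsilon-1}s_n^{3-m}.
\]
Finally $\mathcal{E}_2\geq c\,\xi_n(i_n)b_n(i_{n-1})\geq c\delta_ns_n$ by \eqref{eq:sn}. This proves \eqref{eq:cold}.
\end{proof}

In an actual collision the incoming relative momentum is close to $-1$ and the gain of energy is an integer. Given integers $k_n\geq2$, we define for $\zeta\in X$
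\[
F_n(\zeta):=\Pi_n\zeta+\sqrt{\zeta(i_n)^2-1+k_n}\;\nu_n.
\]
For an orbit $\zeta_{n+1}=F_n(\zeta_n)$ we use the notation
\begin{gather*}
\eta_n:=-\zeta_n(i_n),\qquad E_n:=\eta_n^2-1,\qquad w_n:=\zeta_{n+1}(i_n)=\sqrt{k_n+E_n},\\
\Gamma_n:=M_n^{-1/2}w_n^{3-N},\qquad\Delta_n:=[E_n-n^{-2}\Gamma_n,E_n+n^{-2}\Gamma_n].
\end{gather*}

\begin{prop}\label{orbit}
There is $n_1$ such that for $n\geq n_1$ there are integers $k_n\geq2$, an orbit $\zeta_n$, and parallelepipeds $\Omega_n\subset\Omega_n'$ centred at $\zeta_n$, with the following properties.
\begin{enumerate}
\item $\zeta_n=b_n+O(1)$, $w_n=s_n+O(1)$, $\eta_n>0$ and $E_n=-n^{-2\sigma}+O(n^{-\infty})$.
\item $\Omega_n$ contains a ball of radius $3^{-n}$. The set $\Omega_n'$ contains the $3^{-n}$-neighbourhood of $\Omega_n$ and has diameter $O(n^{-\infty})$.
\item For $\zeta\in\Omega_n'$ we have $\zeta(i_n)<0$, $\zeta(i_n)^2-1\in\Delta_n$ and $F_n(\zeta)\in\Omega_{n+1}$.
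\end{enumerate}
\end{prop}

\begin{proof}
Let $\bar\eta_n:=(1-n^{-2\sigma})^{1/2}$ and
\[
a_n:=b_n-\xi_1+\sum_{l\geq n}(1-\bar\eta_l)\,\Pi_n\cdots\Pi_{l-1}\nu_l,
\]
where an empty product is the identity. Then $a_n=b_n+O(1)$, $a_n(i_n)=-\bar\eta_n$ and $\Pi_na_{n+1}=\Pi_na_n$. Let $k_n$ be the integer part of $a_{n+1}(i_n)^2$, and start the orbit at $\zeta_{n_1}:=a_{n_1}$. As long as $|\zeta_n-a_n|\leq1$, we have
\[
\zeta_{n+1}-a_{n+1}=\Pi_n(\zeta_n-a_n)+O(s_n^{-1}).
\]
Lemma \ref{dual} and \eqref{eq:sn} then give
\[
|\zeta_n-a_n|\leq C\sum_{l<n}M_l^{-\epsilon}\frac{M_{l+1}}{M_n}\leq CnM_n^{-\epsilon}.
\]
If $n_1$ is large, the right-hand side is at most $1$, so the bound holds for all $n\geq n_1$ by induction. This proves (1).

Let $A_n:=\prod_{l<n}(1+5l^{-2})$, a bounded sequence. Define $\Omega_n$ by the inequalities
\[
|(\zeta-\zeta_n)(i)|\leq A_n\xi_n(i)\quad(i\neq i_{n-1}),\qquad|(\zeta-\zeta_n)(i_{n-1})|\leq A_nn^{-2}\delta_n.
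\]
Let $\Omega_n'$ be its dilate about $\zeta_n$ by the factor $1+n^{-2}$. For large $n$, property (2) follows from \eqref{eq:xilower} and $|\xi_n|\leq C/M_n$. The first two claims of (3) follow from \eqref{eq:cold}, which says that $\delta_n\leq CM_n^{-1/4}\Gamma_n$.

Let $\zeta=\zeta_n+d\in\Omega_n'$ and $d':=F_n(\zeta)-\zeta_{n+1}$. By the mean value theorem,
\[
d'=d-(1+\rho)d(i_n)\nu_n,\qquad0\leq\rho\leq C/w_n\leq n^{-3}.
\]
Hence $|d'(i_n)|\leq2n^{-3}A_n\delta_n\leq A_{n+1}(n+1)^{-2}\delta_{n+1}$. If $i$ is a neighbour of $i_n$, then $\xi_{n+1}(i)=\xi_n(i)+\delta_n/2$, and
\[
|d'(i)|\leq(1+n^{-2})A_n\Big(\xi_n(i)+n^{-2}\delta_n+(1+n^{-3})\frac{\delta_n}2\Big)\leq A_{n+1}\xi_{n+1}(i).
\]
At the remaining sites neither $d$ nor $\xi_n$ changes. Thus $F_n(\zeta)\in\Omega_{n+1}$ for large $n$. We finish by discarding finitely many terms of the orbit.
\end{proof}

\section{Construction of the accelerated state}\label{sec:state}

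The $n$-th collision will take place at a time between $T_n$ and $2T_n$, where
\[
T_{n_1}:=1,\qquad T_{n+1}:=w_nT_n/2.
\]
We also set $L_n:=w_nT_n/100$. Since $w_n\to\infty$ and $w_n\leq C2^n$, we have
\begin{equation}\label{eq:scales}
T_n^{1/n}\to\infty,\qquad T_{n+1}\leq C^nT_n,\qquad\log T_n\leq Cn^2,\qquad\Gamma_n\geq C^{-n}.
\end{equation}
A quantity is called \emph{negligible} if it is $O(T_n^{-j})$ for every $j$.

We now define the potential, with one well for each collision. Let $Q(s):=1-4\sech^2(\sqrt2s)$. The spectrum of $-d^2/ds^2+Q$ consists of $[1,\infty)$ and the simple eigenvalue $-1$, with eigenfunction $\sech(\sqrt2s)$. Fix $\chi\in C_c^\infty((-1,1),[0,1])$ which equals $1$ on $[-\frac12,\frac12]$ and for which $(1-\chi^2)^{1/2}$ is smooth. Set
\[
\kappa_n:=\sqrt{-E_n}=n^{-\sigma}+O(n^{-\infty}),\qquad R_n:=n^{\sigma+4},
\]
and write $s=\kappa_n(y-R_n)$. For large $n$ the cells $\{|s|\leq2n^2\}$ are disjoint and lie in $(0,2R_n)$. Define
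\[
V_n(y):=\kappa_n^2\chi\Big(\frac s{2n^2}\Big)Q(s),\qquad\phi_n(y):=c_n\chi\Big(\frac s{n^2}\Big)\sech(\sqrt2s),
\]
where $c_n>0$ is chosen so that $\|\phi_n\|=1$. The support of $\phi_n$ lies in $J_n:=\{|s|\leq n^2\}$. Let $\Theta_n(y):=\int_{-\infty}^y\phi_n^2$.

For $E\in\Delta_n$, with $\eta:=\sqrt{1+E}$ and $w:=\sqrt{k_n+E}$, let
\[
e_{n,E}(t,y):=\frac{e^{-\ii\eta y-\ii t}}{\sqrt{2\eta}}+\frac{e^{\ii wy-\ii k_nt}}{\sqrt{2w}}.
\]
This is the sum of a slow incoming and a fast outgoing wave of equal flux. We couple both to $\phi_n$ through
\begin{equation}\label{eq:Bn}
B_n:=2\Gamma_n^{1/2}\phi_n\,\partial_ye_{n,E_n}.
\end{equation}
For a large $n_0>n_1$ we define $V:=V_0+W$ by
\[
V_0(y):=\sum_{n\geq n_0}V_n(|y|),\qquad W(t,y):=2\sum_{n\geq n_0}\operatorname{Re}B_n(t,|y|).
\]
On the $n$-th cell we have, for $2\alpha+\beta\leq\ell$,
\begin{equation}\label{eq:Vbounds}
|\partial_y^\beta V_0|\leq Cn^{-\sigma(2+\beta)},\qquad|\partial_t^\alpha\partial_y^\beta W|\leq C\Gamma_n^{1/2}w_n^{\ell+1/2}\leq CM_n^{-1/4}.
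\end{equation}
The last inequality is where $N\geq2\ell+4$ enters. By \eqref{eq:sigma}, the first bound is $o(R_n^{-\mu-\beta})$. The second is $O(\exp(-cn^{1/m}))$. Hence $V$ satisfies Condition \ref{cond} if $n_0$ is large, and $W$ decays as stated in Theorem \ref{accel}.

Let $K:=-\ii\partial_t-\partial_y^2+V$ be the two-body Floquet Hamiltonian, self-adjoint on $L^2(\T\times\R)$. We use the same letter for the differential expression. The next proposition says that the slow wave is converted into the fast one. Its proof is given in Section \ref{sec:twobody}.

\begin{prop}\label{convert}
Let $n_0$ be sufficiently large. For $n\geq n_0$ and $E\in\Delta_n$ there is $u^{\loc}_E\in L^2(\T\times\R)$, continuous in $E$ and supported in $|y|\leq L_n$, such that
\[
\|u_E^{\loc}\|\leq Cn^{-2}T_n^{1/2},\qquad\big\|(K-E)(\Theta_ne_{n,E}+u_E^{\loc})\big\|\leq Cn^{-2}T_n^{-1/2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{accel}]
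There are four steps. We first construct a free wave packet for each flight between two collisions. In the second and third steps we compare with the true evolution during the flights and during the collisions. In the last step we pass to the limit. Throughout, $n_0$ is fixed and $n$ is large.

\Step{1} For $\zeta\in\Omega_n'$ write $\eta=-\zeta(i_n)$ and $w=F_n(\zeta)(i_n)$. On functions with Fourier support in $\Omega_n'$ define the isometry $S_n$ by
\[
\widehat{S_nf}(F_n(\zeta)):=(w/\eta)^{1/2}\hat f(\zeta),
\]
and $\widehat{S_nf}:=0$ outside $F_n(\Omega_n')\subset\Omega_{n+1}$. Choose a smooth $0\leq\chi_n\leq1$ which equals $1$ on $\Omega_n$, is supported in $\Omega_n'$ and satisfies $|\partial^\alpha\chi_n|\leq C_\alpha^n$. Define
\begin{align*}
\cX_n&:=\big\{x'-4\tau T_n\nu_{n-1}\,\big|\,x'\perp\nu_{n-1},\ |x'|\leq10T_{n-1},\ 1+\tfrac1n\leq\tau\leq2-\tfrac1n\big\},\\
\cZ_n(t)&:=\big\{x+2t\zeta+x''\,\big|\,x\in\cX_n,\ \zeta\in\Omega_n',\ |x''|\leq T_{n-1}\big\}.
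\end{align*}
We claim that the norms of
\begin{equation}\label{eq:micro}
(1-\one_{\cZ_n(t)})U_0(t)\chi_n(p)\one_{\cX_n},\qquad(1-\one_{\cX_{n+1}})S_n\chi_n(p)\one_{\cX_n}
\end{equation}
are negligible, uniformly in $0\leq t\leq4T_n$.

The kernel of either operator at $(q,x)$ is an oscillatory integral over the final momentum. The gradient of the phase is $q-x-2t\zeta$ in the first case. In the second it is $q-\tilde x$, where
\[
\tilde x:=\Pi_nx-(w/\eta)x(i_n)\nu_n.
\]
For $x\in\cX_n$ we have $|\Pi_nx|\leq9T_n$ and $x(i_n)=2\tau T_n+O(T_{n-1})$. By Proposition \ref{orbit} this gives $\tilde x(i_n)=-4T_{n+1}(\tau+O(n^{-3}))$. Thus the $T_{n-1}$-neighbourhood of $\tilde x$ lies in $\cX_{n+1}$.

In both cases the gradient therefore has length at least $T_{n-1}$, and at least $|q|/2$ when $|q|\geq C^nT_n$. The higher derivatives of the phase are bounded by $C_\alpha^nT_{n-1}$, and the derivatives of the amplitude by $C_\alpha^n$. Integrating by parts $j$ times bounds the kernel by $C_j^n(T_{n-1}+|q|)^{-j}$. Since $\cX_n$ has volume $O(T_n^m)$, the Hilbert--Schmidt norms are negligible by \eqref{eq:scales}. This proves the claim.

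For a large $n_2$, take a smooth bump function in a ball of radius $3^{-n_2}$ inside $\Omega_{n_2}$. Translate its normalised inverse Fourier transform to the centre of $\cX_{n_2}$, and call the result $\tilde f_{n_2}$. Its norm outside $\cX_{n_2}$ is negligible. For $n\geq n_2$ put
\[
f_n:=\chi_n(p)\one_{\cX_n}\tilde f_n,\qquad\tilde f_{n+1}:=S_nf_n.
\]
All these vectors have norm at most $1$. We have $\chi_n(p)\tilde f_n=\tilde f_n$, so $f_n-\tilde f_n$ is negligible by \eqref{eq:micro}. If $n_2$ is large, it follows that $\|f_n\|\geq1/2$ for all $n\geq n_2$. Up to a negligible error, $U_0(t)f_n$ is supported in $\cZ_n(t)$.

\Step{2} Let $T_{n-1}/4\leq t\leq4T_n$ and $q\in\cZ_n(t)$. Recall that $\min_{i\neq i_n}\zeta_n(i)\to\infty$, that $\zeta_n(i_{n-1})=w_{n-1}$ and that $2T_n=w_{n-1}T_{n-1}$. With $\tau\in[1,2]$ as in the definition of $\cX_n$, the gaps satisfy
\begin{equation}\label{eq:geometry}
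\begin{aligned}
q(i)&\geq t\zeta_n(i)\qquad\text{for }i\neq i_{n-1},i_n,\\
q(i_{n-1})&=2w_{n-1}(t-\tau T_{n-1})+O(t),\\
q(i_n)&=2(\tau T_n-t)+o(T_n).
\end{aligned}
\end{equation}
For $3T_{n-1}\leq t\leq T_n/2$ all gaps are therefore at least $t$. By \eqref{eq:gaps}, the total potential is $O(t^{-\mu})$ on $\cZ_n(t)$. Set
\[
\psi_n:=U(0,T_n/2)U_0(T_n/2)f_n.
\]
Duhamel's formula gives
\begin{equation}\label{eq:flight}
\|U(t,0)\psi_n-U_0(t)f_n\|\leq CT_{n-1}^{1-\mu}\leq Cn^{-2},\qquad3T_{n-1}\leq t\leq T_n/2.
\end{equation}

\Step{3} Let $t\in\mathcal{I}:=[T_n/4,4T_n]$, and use the coordinates $y=x(i_n)$, $x^\perp=\Pi_nx$. Let $p_\perp$ be the momentum conjugate to $x^\perp$. By Proposition \ref{orbit}(3) we can write
\[
f_n(y,x^\perp)=\frac1{\sqrt{2\pi}}\int_{\Delta_n}\frac{e^{-\ii\eta y}}{\sqrt{2\eta}}\,f^\sharp(E,x^\perp)\,dE,\qquad\|f^\sharp\|=\|f_n\|,
\]
with $\eta=\sqrt{1+E}$. Put $f^\sharp_t:=e^{-\ii tp_\perp^2}f^\sharp$ and
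\begin{align*}
\Psi(t)&:=\frac1{\sqrt{2\pi}}\int_{\Delta_n}e^{-\ii Et}\big(\Theta_ne_{n,E}+u^{\loc}_E\big)(t,y)\,f^\sharp_t(E,x^\perp)\,dE\\
&\phantom{:}=\Theta_n(y)\big(U_0(t)f_n+U_0(t)S_nf_n\big)+\Psi^{\loc}(t).
\end{align*}
Lemma \ref{plancherel}, Proposition \ref{convert} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:residual}
\begin{gathered}
\int_{\mathcal{I}}\|\Psi^{\loc}(t)\|^2dt\leq Cn^{-4}T_n,\\
\int_{\mathcal{I}}\big\|\big(\ii\partial_t-p^2-V(t,y)\big)\Psi(t)\big\|\,dt\leq Cn^{-2}.
\end{gathered}
\end{equation}

We turn to the other pair potentials. We may replace $S_nf_n$ by $f_{n+1}$. By \eqref{eq:geometry}, for $t\in\mathcal{I}$ all gaps other than $y$ are at least $t$ on $\cZ_n(t)\cup\cZ_{n+1}(t)$. Also $y>0$ on the support of $\Theta_n$. So the other potentials, applied to the first term of $\Psi(t)$, give $O(T_n^{-\mu})$.

The vectors $f_t^\sharp$ and $U_0(t)f_n$ have the same distribution in $x^\perp$. By the Cauchy--Schwarz inequality in $E$, the part of $\Psi^{\loc}$ with $x^\perp\notin\Pi_n\cZ_n(t)$ is thus negligible in $L^2(\mathcal{I};\cH)$. In the remaining part $|y|\leq L_n$ and $x^\perp=\Pi_nq$ for some $q\in\cZ_n(t)$. For a neighbour $i$ of $i_n$ we have $\zeta_n(i)\geq w_n/3$ by \eqref{eq:sn}, and $q(i)\geq t\zeta_n(i)/2$ by \eqref{eq:geometry}. Hence
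\[
x(i)=q(i)-\frac{y-q(i_n)}2\geq\frac{w_nT_n}{24}-\frac{L_n}2-5T_n\geq3L_n.
\]
For $|i-i_n|>1$ we have $x(i)=q(i)\geq t$. By \eqref{eq:gaps}, every other pair is again separated by at least $T_n/4$. Together with \eqref{eq:residual} this gives
\begin{equation}\label{eq:fullresidual}
\int_{\mathcal{I}}\|(\ii\partial_t-H(t))\Psi(t)\|\,dt\leq Cn^{-2}+CT_n^{1-\mu}\leq Cn^{-2}.
\end{equation}
Here the derivatives are taken in the sense of distributions. Since $\Psi$ and the source term lie in $L^1(\mathcal{I};\cH)$ and $V$ is bounded, $\Psi$ has a continuous version which obeys Duhamel's formula.

By \eqref{eq:residual} we can choose $t'\in[T_n/4,T_n/2]$ and $t''\in[3T_n,4T_n]$ at which $\|\Psi^{\loc}\|\leq Cn^{-2}$. According to \eqref{eq:geometry}, $\Theta_n=1$ on $\cZ_n(t')$ and on $\cZ_{n+1}(t'')$, while $\Theta_n=0$ on $\cZ_{n+1}(t')$ and on $\cZ_n(t'')$. Therefore
\[
\Psi(t')=U_0(t')f_n+O(n^{-2}),\qquad\Psi(t'')=U_0(t'')f_{n+1}+O(n^{-2}).
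\]
Combining this with \eqref{eq:flight} and \eqref{eq:fullresidual}, we obtain
\begin{equation}\label{eq:collision}
\sup_{t'\leq t\leq t''}\|U(t,0)\psi_n-\Psi(t)\|\leq Cn^{-2},\qquad\|\psi_{n+1}-\psi_n\|\leq Cn^{-2}.
\end{equation}

\Step{4} The limit $\psi:=\lim\psi_n$ exists, $\|\psi\|\geq1/2$ and $\|\psi-\psi_n\|\leq C/n$. On $\Omega_n'$ we have $|\Pi_n\zeta|\geq cM_n$. Both $U_0(t)f_n$ and $\Psi(t)$ therefore have momentum support in $\{|p|\geq cM_n\}$. By \eqref{eq:flight} and \eqref{eq:collision},
\[
\|\one_{|p|<cM_n}U(t,0)\psi\|\leq C/n,\qquad3T_{n-1}\leq t\leq3T_n.
\]
For these $t$ we have $\log\Lambda(t)\leq Cn^{1/N}$ by \eqref{eq:scales}, whereas $\log M_n\geq cn^{1/(N-1)}$. This proves \eqref{eq:accel}. Finally, Step 2 shows that at $t=T_n/2$ the state is supported in the chamber where all gaps are positive, up to an error $O(1/n)$.
\end{proof}

\section{The two-body problem near a bound state}\label{sec:twobody}

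It remains to prove Proposition \ref{convert}. Fix $n\geq n_0$ and $E\in\Delta_n$. We drop the index $n$ from $\phi_n,\Theta_n,\kappa_n,\Gamma_n,T_n,L_n$ and set $z:=E+\ii/T$. Then $|z-E_n|\leq\Gamma$ by \eqref{eq:scales}. In this section constants are independent of $n_0$, $n$ and $E$. The letter $\vartheta$ denotes quantities which tend to zero as $n_0\to\infty$, uniformly in $n$ and $E$.

The wells on the negative half line get negative indices: $\phi_{-l}(y):=\phi_l(-y)$, $J_{-l}:=-J_l$, $\kappa_{-l}:=\kappa_l$ and $E_{-l}:=E_l$. Sums over $l$ run over $|l|\geq n_0$. For functions of $y$ we put
\[
[u]^2:=\sum_l\kappa_l^2\|\one_{J_l}u\|^2,\qquad[f]_*^2:=\sum_ll^2\kappa_l^{-2}\|\one_{J_l}f\|^2.
\]
Let $h:=-\partial_y^2+V_0$. The function $(h-E_l)\phi_l$ is supported in $J_l$, and
\begin{equation}\label{eq:quasimode}
\|(h-E_l)\phi_l\|\leq C\kappa_l^2e^{-cl^2}.
\end{equation}

\begin{lemma}\label{static}
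Let $u\in H^2(\R)$ be orthogonal to $\phi_{\pm n}$ and let $a=(a_+,a_-)\in\mathbb{C}^2$. Suppose that $f:=(h-z)(a_+\phi_n+a_-\phi_{-n}+u)$ is supported in $\bigcup_lJ_l$. If $n_0$ is large, then
\[
[u]\leq C[f]_*+Ce^{-cn^2}|a|.
\]
\end{lemma}

\begin{proof}
We apply the IMS formula with the cutoffs $j_l$ which occur in the definition of $\phi_l$, and with $j_\infty:=(1-\sum_lj_l^2)^{1/2}$. The spectral properties of $Q$ give
\[
(j_lu,hj_lu)\geq\kappa_l^2\big(\|j_lu\|^2-2|(\phi_l,u)|^2\big).
\]
On the support of $j_\infty$ we have $V_0\geq\frac34\sum_l\kappa_l^2\one_{J_l}$. The localisation error is at most $C\sum_ll^{-4}\kappa_l^2\one_{J_l}$. Hence
\begin{equation}\label{eq:ims}
\tfrac12[u]^2\leq(u,hu)+2\sum_{|l|\neq n}\kappa_l^2|(\phi_l,u)|^2.
\end{equation}
Pair the equation with $u$ and take the real part. Since $E<0$, we get
\[
(u,hu)\leq[u]\big([f]_*+Ce^{-cn^2}|a|\big).
\]
For $|l|\neq n$, Proposition \ref{orbit}(1) implies $|E_l-z|\geq c\kappa_l^2/|l|$. Pairing the equation with $\phi_l$ and using \eqref{eq:quasimode}, we find
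\[
\kappa_l|(\phi_l,u)|\leq C|l|\big(\kappa_l^{-1}\|\one_{J_l}f\|+e^{-cl^2}\kappa_l\|\one_{J_l}u\|\big).
\]
Inserting these two bounds in \eqref{eq:ims} proves the lemma.
\end{proof}

Let $P$ denote the mean over $t$ and $\bar P:=1-P$. Then $P$ commutes with $V_0$, and $PWP=0$. We write $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for the norms of $L^1(\R;L^2(\T))$ and $L^\infty(\R;L^2(\T))$. The potential $W$ is supported in $\bigcup_lJ_l$, so \eqref{eq:Vbounds} gives
\begin{equation}\label{eq:small}
\|Vv\|_1\leq\vartheta\|v\|_\infty,\qquad\|Wu\|_1\leq\vartheta[u],\qquad[PWv]_*\leq\vartheta\|v\|_\infty.
\end{equation}

Let $K_0:=-\ii\partial_t-\partial_y^2$. On $\ran\bar P$ define $G_0:=(K_0-z)^{-1}$ and $G:=(\bar PK\bar P-z)^{-1}$. On the harmonic $e^{-\ii jt}$, $j\neq0$, the operator $G_0$ has the kernel
\begin{equation}\label{eq:green}
\frac{\ii}{2\lambda_j}e^{\ii\lambda_j|y-y'|},\qquad\lambda_j:=\sqrt{z+j},\quad\operatorname{Im}\lambda_j>0,\quad|\lambda_j|\geq\tfrac12|j|^{1/2}.
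\end{equation}
By \eqref{eq:small}, the Neumann series for $G$ converges from $L^1$ to $L^\infty$. For $f=\bar Pf$ in $L^1\cap L^2$ we obtain
\begin{equation}\label{eq:G}
\|Gf\|_\infty+\|\partial_yGf\|_\infty\leq C\|f\|_1,\qquad\|Gf\|_\infty\leq C\|G_0f\|_\infty.
\end{equation}
The same bounds hold for the adjoints. The next lemma is the Fermi Golden Rule for the $n$-th pair of wells.

\begin{lemma}\label{fgr}
Let $\beta_\pm:=W\phi_{\pm n}$, and let $\Sigma$ be the $2\times2$ matrix with entries $(\beta_\iota,G\beta_{\iota'})$, $\iota,\iota'\in\{+,-\}$. Then
\[
\|G\beta_\pm\|_\infty+\|G^*\beta_\pm\|_\infty\leq C\Gamma^{1/2},\qquad\|\Sigma-\ii\Gamma\|\leq\vartheta\Gamma.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Bn},
\[
\beta_+=\Gamma^{1/2}\phi^2\sum_{j=\pm1,\pm k_n}\omega_j\sqrt{2|q_j|}\,e^{\ii q_jy-\ii jt},
\]
where $|\omega_j|=1$, $q_1=-\eta_n$, $q_{k_n}=w_n$ and $q_{-j}=-q_j$. Also $\beta_-(t,y)=\beta_+(t,-y)$. Formula \eqref{eq:green} gives the first bound for $G_0$ and $G_0^*$, and \eqref{eq:G} transfers it to $G$ and $G^*$. By the resolvent identity and \eqref{eq:small}, replacing $G$ by $G_0$ changes $\Sigma$ by at most $\vartheta\Gamma$. Now
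\[
(\beta_+,G_0\beta_+)=\Gamma\sum_j\frac{\ii|q_j|}{\lambda_j}\iint\phi^2(y)\phi^2(y')e^{\ii\lambda_j|y-y'|-\ii q_j(y-y')}dy\,dy'.
\]

For $j<0$ we have $\operatorname{Im}\lambda_j\geq1/2$. Since $\phi^2\leq C\kappa$, these terms are $O(\kappa\Gamma)$. For $j>0$ we may replace $\lambda_j$ by $|q_j|$ at the cost of $O(\Gamma^2R_n)$. The exponent then vanishes on one of the half planes $\pm(y-y')>0$, which contributes $1/2$ to the double integral. On the other half plane an integration by parts gives $O(\kappa)$, because $\int|(\phi^2)'|\leq C\kappa$. So the diagonal entries equal $\ii\Gamma+O(\kappa\Gamma)$.

In the off-diagonal entries the exponent is $\ii\lambda_j(y+y')-\ii q_j(y-y')$. The terms with $j<0$ are again $O(\kappa\Gamma)$. For $j>0$ the integrand oscillates with frequency $2|q_j|$ in one of the two variables, and these terms are $O(\kappa\Gamma)$ as well.
\end{proof}

We combine the two lemmas by a Feshbach reduction. For $r\in L^2(\T\times\R)$ with $Pr$ supported in $\bigcup_lJ_l$, set
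\[
\|r\|_*:=\Gamma^{-1/2}\sum_\pm|(\phi_{\pm n},r)|+[Pr]_*+\|\bar Pr\|_1.
\]

\begin{lemma}\label{resolvent}
If $n_0$ is large, then $v:=(K-z)^{-1}r$ satisfies
\[
\|v\|\leq CT^{1/2}\|r\|_*,\qquad\|\one_{|y|\leq L}\partial_yv\|\leq Cw_nT^{1/2}\|r\|_*.
\]
\end{lemma}

\begin{proof}
Write $Pv=a_+\phi_n+a_-\phi_{-n}+u$ with $u\perp\phi_{\pm n}$. The equation for $v$ reads
\begin{equation}\label{eq:feshbach}
\begin{aligned}
\bar Pv&=G(\bar Pr-Wu-a_+\beta_+-a_-\beta_-),\\
(h-z)Pv&=Pr-PW\bar Pv.
\end{aligned}
\end{equation}
Lemmas \ref{static} and \ref{fgr}, together with \eqref{eq:small} and \eqref{eq:G}, give
\begin{align*}
\|\bar Pv\|_\infty&\leq C\|r\|_*+\vartheta[u]+C\Gamma^{1/2}|a|,\\
[u]&\leq C\|r\|_*+\vartheta\|\bar Pv\|_\infty+\vartheta\Gamma^{1/2}|a|.
\end{align*}
Here we used that $e^{-cn^2}\leq\vartheta\Gamma$. Pairing the second equation in \eqref{eq:feshbach} with $\phi_{\pm n}$ yields
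\[
\big((E_n-z-\Sigma)a\big)_\pm=(\phi_{\pm n},r)-(G^*\beta_\pm,\bar Pr-Wu)-((h-E_n)\phi_{\pm n},Pv).
\]
Since $|E_n-z-\ii\Gamma|\geq\Gamma$, Lemma \ref{fgr} and \eqref{eq:quasimode} imply
\[
\Gamma^{1/2}|a|\leq C\|r\|_*+\vartheta[u]+\vartheta\Gamma^{1/2}|a|.
\]
For large $n_0$ these three inequalities give
\[
\Gamma^{1/2}|a|+[u]+\|\bar Pv\|_\infty\leq C\|r\|_*.
\]
Consequently $T^{-1}\|v\|^2=\operatorname{Im}(r,v)\leq C\|r\|_*^2$, which is the first claim.

We have $\|\beta_\pm\|_1\leq C(w_n\Gamma)^{1/2}$. So \eqref{eq:G} and the first equation in \eqref{eq:feshbach} give $\|\partial_y\bar Pv\|_\infty\leq Cw_n^{1/2}\|r\|_*$. The second equation gives $\|\partial_yPv\|\leq C(\|v\|+\|Pr\|)$. As $L\leq w_nT$, the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convert}]
We write down an approximate solution and correct it by means of Lemma \ref{resolvent}.

\Step{1} Let $e:=e_{n,E}$, so that $(K_0-E)e=0$. Let $B'$ and $B''$ be the parts of $B_n$ which are proportional to $e^{-\ii t}$ and to $e^{-\ii k_nt}$. Define
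\[
u_1:=-\Gamma^{-1/2}\phi\Big(\frac{\overline{B'}}2+\frac{\overline{B''}}{2k_n}\Big),\qquad r:=(K-E)\big(\Theta e+\Gamma^{-1/2}\phi+u_1\big).
\]
Using $\Theta'=\phi^2$ and \eqref{eq:Bn}, we find $r=r_1+r_2+r_3+r_4$ with
\begin{align*}
r_1&:=2\phi^2\partial_y(e_{n,E_n}-e)-(\phi^2)'e,&r_2&:=(K_0-E)u_1+\Gamma^{-1/2}\overline{B_n}\phi,\\
r_3&:=\Gamma^{-1/2}(h-E)\phi,&r_4&:=V(\Theta e+u_1).
\end{align*}

The terms $r_1$ and $r_2$ have mean zero in $t$. We have $\|r_1\|_1\leq C\Gamma R_n+C\kappa$. The operator $K_0-E$ multiplies the plane waves in $\overline{B'}$ and $\overline{B''}$ by $2+E_n-E$ and by $2k_n+E_n-E$, respectively. The leading terms of $r_2$ therefore cancel. Each remaining term contains $E_n-E$ or a derivative of $\phi^2$, and we get $\|r_2\|_1\leq C\kappa$.

Since $E\in\Delta_n$, \eqref{eq:quasimode} gives $\|r_3\|_*\leq Cn^{-2}$.

The function $\Theta e+u_1$ is bounded, has mean zero in $t$ and vanishes to the left of $J_n$. By \eqref{eq:Vbounds},
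\[
\|r_4\|_1\leq C\sum_{l\geq n}l^2\kappa_l\leq Cn^{3-\sigma},\qquad[Pr_4]_*=O(n^{-\infty}),\qquad(\phi_{-n},r_4)=0.
\]
It remains to estimate $(\phi,r_4)$. At $E=E_n$ the two waves in $e$ have opposite currents, that is
\[
P\big(\overline{\partial_ye}\;e\big)=\frac{\ii}2-\frac{\ii}2=0.
\]
Hence $(\phi,W\Theta e)$ vanishes at $E=E_n$, and it is $O(\Gamma^{3/2}R_n)$ for $E\in\Delta_n$. Moreover
\[
|(\phi,Wu_1)|=\Gamma^{-1/2}\int\phi^2\Big(\frac{|B'|^2}2+\frac{|B''|^2}{2k_n}\Big)dy\leq C\Gamma^{1/2}\kappa.
\]
Altogether $\|r\|_*\leq Cn^{-2}$.

\Step{2} Let $v:=(K-z)^{-1}r$, $\chi_L(y):=\chi(y/L)$ and
\[
u_E^{\loc}:=\Gamma^{-1/2}\phi+u_1-\chi_Lv.
\]
This function is supported in $|y|\leq L$ and depends continuously on $E$. Its norm is at most $Cn^{-2}T^{1/2}$, by Lemma \ref{resolvent} and \eqref{eq:scales}. Furthermore
\[
(K-E)(\Theta e+u_E^{\loc})=(1-\chi_L)r-\frac{\ii}T\chi_Lv+2\chi_L'\partial_yv+\chi_L''v.
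\]
The first term equals $(1-\chi_L)V\Theta e$, and its norm is at most $CL^{1/2-\mu}\leq Cn^{-2}T^{-1/2}$. Since $L=w_nT/100$, Lemma \ref{resolvent} bounds the other three terms by $Cn^{-2}T^{-1/2}$. This proves the proposition, and with it Theorems \ref{accel} and \ref{incomplete}.
\end{proof}

\end{document}
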